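\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Def}{Definition}[section]

\begin{document}

\title[Gross--Pitaevskii in the plane]{\bf Scattering for the two-dimensional Gross--Pitaevskii equation in Fourier--Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant solution of the Gross--Pitaevskii equation in two space dimensions is shown to be asymptotically stable. Perturbations which are small in $L^q\cap\widehat H^{s,r}$, where $s>2$, $1\le q<r$ and $r$ is close to $1$, decay uniformly and scatter in the energy norm. This includes all small perturbations in $W^{3,1}$. Neither weights nor symmetry are required. In the energy space the corresponding statement is false, because there are travelling waves of arbitrarily small energy.
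\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35Q55, 35B40}

\section{Introduction}

\noindent
Let $\psi:\R^{1+n}\to\mathbb C$ satisfy $|\psi|\to1$ at spatial infinity. The Gross--Pitaevskii equation reads
\begin{equation}\label{GP}
i\partial_t\psi+\Delta\psi=(|\psi|^2-1)\psi\,.
\end{equation}
It conserves the energy
$$\mathcal E(\psi)=\int_{\R^n}\Big(\frac12|\nabla\psi|^2+\frac14(|\psi|^2-1)^2\Big)dx\,.$$
For $n=2,3$, G\'erard \cite{Ge} proved that every datum of finite energy has a unique global solution which is continuous with values in the energy space.

We are interested in solutions near $\psi=1$. Write $\psi=1+u$, $u=u_1+iu_2$, and let $H$ and $U$ be the Fourier multipliers with symbols
$$H(\xi)=|\xi|\sqrt{2+|\xi|^2}\,,\qquad U(\xi)=\frac{|\xi|}{\sqrt{2+|\xi|^2}}\,.$$
In the variable $v=u_1+iUu_2$ the linearized equation is $\partial_tv+iHv=0$, and the quadratic part of the energy is comparable to $\|v\|_{H^1}^2$. The scattering problem asks whether every small localized perturbation approaches a linear wave $e^{-itH}f_\pm$ in this norm as $t\to\pm\infty$.

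Gustafson, Nakanishi and Tsai answered this positively for $n\ge4$ in \cite{GNT1}, and for $n=3$ and data in a weighted Sobolev space in \cite{GNT3}. Guo, Hani and Nakanishi \cite{GHN} replaced the weight in three dimensions by angular regularity. For $n=2$ the closest result is \cite{GNT2}, where solutions with a prescribed dispersive behaviour at $t=\infty$ are constructed. To my knowledge, scattering for the initial value problem in the plane has remained open, even for small Schwartz data.

There are three difficulties for $n=2$. First, the nonlinearity is quadratic and linear waves decay only like $t^{-1}$. Second, there are three-wave resonances $H(\xi+\eta)=H(\xi)+H(\eta)$, and $v$ interacts with $\bar v$. The latter interaction is excluded in the work of Germain, Masmoudi and Shatah \cite{GMS} on planar quadratic Schr\"odinger equations. Third, B\'ethuel, Gravejat and Saut \cite{BGS1} found travelling waves of arbitrarily small energy, and these do not decay.

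The third difficulty indicates which norms to use. In the small energy limit, $|\psi|^2-1$ is approximately of the form $Q_\lambda(x)=\lambda^2Q(\lambda x_1,\lambda^2x_2)$ with $\lambda\to0$, which is the scaling of the KP-I equation \cite{BGS2}. For the Fourier--Lebesgue norms $\|f\|_{\widehat H^{s,r}}=\|\jb\xi^s\widehat f\|_{L^{r'}}$, $\frac1r+\frac1{r'}=1$, we have
$$\|Q_\lambda\|_{\widehat H^{0,r}}=\lambda^{2-\frac3r}\|Q\|_{\widehat H^{0,r}}\,.$$
These profiles are therefore small for $r=2$, but large for $r$ near $1$.

The present paper proves scattering for $n=2$ and small data in $L^q\cap\widehat H^{s,r}$ with $r$ near $1$. The basic idea comes from Pecher's work on the Yang--Mills system \cite{P}. Near $r=1$ a bilinear estimate amounts to a bound for integrals over the level sets of the resonance function. This gives room which is absent for $r=2$, and one then interpolates with an $L^2$ theory. The approach goes back to Vargas and Vega \cite{VV} and Gr\"unrock \cite{G,G1}. For the wave equation the integrals were estimated by Foschi and Klainerman \cite{FK}.

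Pecher uses the extra room at high frequencies and for short times. We use it mainly at low frequencies and for long times. At $r=2$ we apply the nonlinear Loomis--Whitney inequality \cite{BCW,BHT}, as was done for the Zakharov system in \cite{BHHT}. The outcome is an estimate on $[T,2T]$ which loses only a power of $\log T$.

To overcome this loss we split the solution on $[T,2T]$ into the linear wave determined at the much earlier time $T^\kappa$ and a remainder. Every term which is at most linear in the remainder gains a power of $T$. This follows from the smoothing of a Radon transform along the resonant curves; $L^2$ bounds of this kind were used for the Euler--Maxwell system by Deng, Ionescu and Pausader \cite{DIP}. The other terms are at least quadratic in the remainder and therefore tolerate logarithms.

Section 2 contains the normal form of \cite{GNT2} and the results (Theorem \ref{Thm} and Corollary \ref{Corol}). Section 3 collects the linear estimates and the facts which we quote. In Section 4 we reduce the nonlinearity to model terms, state the two estimates needed for them, and study the resonant set. Section 5 treats the cases $r=1$ and $r=2$. In Section 6 we interpolate and construct the solution.

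\section{Main results}

From now on $n=2$. With $\varrho=|\psi|^2-1=2u_1+|u|^2$, equation \eqref{GP} becomes
\begin{equation}\label{sys}
\partial_tu_1=-\Delta u_2+\varrho u_2\,,\qquad \partial_tu_2=\Delta u_1-\varrho-\varrho u_1\,.
\end{equation}
Following \cite{GNT2,GNT3} we introduce
\begin{equation}\label{defz}
z=u_1+(2-\Delta)^{-1}|u|^2+iUu_2\,,
\end{equation}
so that $(2-\Delta)\operatorname{Re}z=\varrho-\Delta u_1$. Suppose that the second equation in \eqref{sys} holds, and let $e=\partial_tu_1+\Delta u_2-\varrho u_2$ be the defect in the first. Then
$$\partial_t\varrho=-2\Delta u_2-2\operatorname{div}(u_1\nabla u_2-u_2\nabla u_1)+2(1+u_1)e\,,$$
and hence
\begin{equation}\label{defect}
(2-\Delta)(\partial_t\operatorname{Re}z+\Delta u_2)=-4\operatorname{div}(u_1\nabla u_2)-\Delta(|u|^2u_2)+(2-\Delta+2u_1)e\,.
\end{equation}
Thus \eqref{sys} leads to
\begin{equation}\label{zeq}
\partial_tz+iHz=\NN(z)\,,\qquad z(0)=z_0\,,
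\end{equation}
where
\begin{equation}\label{defN}
\NN(z)=-4(2-\Delta)^{-1}\operatorname{div}(u_1\nabla u_2)+U^2(|u|^2u_2)-iU(2u_1^2+|u|^2u_1)\,.
\end{equation}
Here $u$ is recovered from $z$ by
\begin{equation}\label{inv}
u_2=U^{-1}\operatorname{Im}z\,,\qquad u_1=\operatorname{Re}z-(2-\Delta)^{-1}(u_1^2+u_2^2)\,.
\end{equation}

Given $s>2$ and $20\le r'<\infty$, we put
$$W=U^{\frac18}\jb\nabla^s\,,\quad \|f\|_\HH=\|\widehat{Wf}\|_{L^{r'}}\,,\quad \Lambda=U^{-1}\jb\nabla\,,\quad \delta=\tfrac1{20}\min(s-2,1)\,.$$
Note that $1\le\Lambda(\xi)\sim|\xi|+|\xi|^{-1}$. Since $\frac98+\delta<2(\frac23-\frac1{r'})$ and $s-\delta>2$, H\"older's inequality gives
\begin{equation}\label{emb}
\|f\|_{H^1}+\|\widehat{U^{-1}f}\|_{L^1\cap L^{3/2}}\lesssim\|\Lambda^{-\delta}f\|_\HH\le\|f\|_\HH\,.
\end{equation}
Let $\mathcal W=\mathcal F^{-1}L^1$ be the Wiener algebra. If $z$ is small in $\HH$, then \eqref{inv} has a unique small solution $u_1\in\mathcal W$, found by iteration. The iteration also converges in $L^2$, and
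\begin{equation}\label{ubound}
\|u\|_{\mathcal W\cap L^3}+\|u_1\|_{L^2}+\|\nabla u\|_{L^2}\lesssim\|z\|_\HH\,,\qquad \|u\|_{L^\infty}\lesssim\|z\|_{L^\infty}+\|U^{-1}z\|_{L^\infty}\,.
\end{equation}
In these norms $u$ depends continuously on $z$.

\begin{theorem}\label{Thm}
For every $s>2$ there is $r_0>1$ with the following property. Let $1\le q<r<r_0$ and $\nu\ge4$. If $\epsilon>0$ is sufficiently small and
$$\|z_0\|_{L^q}+\|z_0\|_\HH\le\epsilon\,,$$
then \eqref{zeq} has a solution $z\in C^0(\R,\HH)$ with $\|z(t)\|_\HH\le4\epsilon$. Moreover, there are $f_\pm\in\HH$ such that for $\pm t\ge0$
$$\|z(t)-e^{-itH}f_\pm\|_\HH+\|z(t)\|_{L^\infty}+\|U^{-1}z(t)\|_{L^\infty}\lesssim\epsilon\,\big(\log(2+|t|)\big)^{-\nu}\,.$$
\end{theorem}

\begin{Cor}\label{Corol}
Let $s,q,r,\nu$ be as in Theorem \ref{Thm}, and let $\epsilon=\|u_0\|_{L^q}+\|u_0\|_{\widehat H^{s,r}}$ be sufficiently small. Then the finite energy solution $\psi=1+u$ of \eqref{GP} on $\R^{1+2}$ with $u(0)=u_0$ satisfies
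$$\|\psi(t)-1\|_{L^\infty}\lesssim\epsilon\,\big(\log(2+|t|)\big)^{-\nu}\,,$$
and there are $f_\pm\in H^1$ with
$$\|u_1(t)+iUu_2(t)-e^{-itH}f_\pm\|_{H^1}\to0\qquad(t\to\pm\infty)\,.$$
In particular this applies to all small $u_0\in W^{3,1}(\R^2)$.
\end{Cor}

\begin{proof}[Proof of the Corollary]
The space $\widehat H^{s,r}$ is an algebra contained in $L^\infty$. The operator $U$ is convolution with a finite measure \cite[Ch.~V, \S3.2]{St}. Hence the function $z_0$ given by \eqref{defz} is $O(\epsilon)$ in $L^q\cap\HH$. Let $z$ be the solution from Theorem \ref{Thm} and define $u$ by \eqref{inv}. Then $u(0)=u_0$.

We check that $u$ solves \eqref{sys}. The second equation is the imaginary part of \eqref{zeq}. The space $\mathcal B=\mathcal F^{-1}(L^1+L^{r'})$ is a module over $\mathcal W$, and $z,u_2\in C^0(\R,\mathcal W)\cap C^1(\R,\mathcal B)$. By \eqref{inv} the same holds for $u_1$, so $e(t)\in\mathcal B$. Comparing \eqref{defect} with the real part of \eqref{zeq} gives $e=-2(2-\Delta)^{-1}(u_1e)$. Since $u_1$ is small in $\mathcal W$, we conclude that $e=0$.

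By \eqref{ubound}, $1+u$ is continuous in the energy space, so it is the solution of \cite{Ge}. The decay follows from \eqref{ubound}. Scattering follows from \eqref{emb} and
$$\|(2-\Delta)^{-1}|u|^2\|_{H^1}\lesssim\|u\|_{L^3}^{3/2}\|u\|_{L^\infty}^{1/2}\to0\,.$$
Finally, $W^{3,1}\subset L^1\cap\widehat H^{\frac52,r}$ for $r'>4$.
\end{proof}

The proof does not yield the linear decay rate $t^{-1}$, and we do not try to optimize $r_0$.

We use the following notation. The Fourier transforms in space and in space-time are $\widehat f$ and $\widetilde z$. We write $\xi\wedge\eta$ for the determinant of two vectors in $\R^2$, and we also regard $H$ and $U$ as functions of $|\xi|$. For $N\ge2$ let
$$\Omega_N=\{N^{-1}\le|\xi|\le N\}\,,$$
and let $\Pi_N$ be the sharp Fourier projection onto $\Omega_N$. Let $\beta_N$ be a smooth radial cutoff which equals $1$ on $\Omega_N$, is supported in $\Omega_{2N}$, and satisfies $|\partial^\alpha\beta_N|\lesssim N^{|\alpha|}$. The constants $C,c>0$ may change from line to line. They never depend on $N$, $T$, $\epsilon$ or on the degree $m$ of a multilinear term.

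\begin{Def}
For $T\ge2$ put
$$L=\log_2T\,,\quad\sigma=\tau+H(\xi)\,,\quad\omega=|\sigma|+T^{-1}\,,\quad\ell=\log^2(2+T|\sigma|)\,.$$
For $1\le r\le2$ the spaces $X^r_T$ and $Y^r_T$ are given by the norms
$$\|z\|_{X^r_T}=\|\omega^{\frac1r}\ell\,\widetilde z\|_{L^{r'}_{\tau\xi}}\,,\qquad\|F\|_{Y^r_T}=\|(\jb\sigma/\omega)^{\frac1{r'}}\widetilde F\|_{L^{r'}_{\tau\xi}}\,.$$
For the exponent $r$ of Theorem \ref{Thm} we abbreviate $\|z\|_X=\|Wz\|_{X^r_T}$ and $\|F\|_Y=\|WF\|_{Y^r_T}$. We call $|\sigma|$ the modulation.
\end{Def}

\section{Preliminaries}

The spaces $X_T^r$ are variants of those in \cite{G}, adapted to the time scale $T$.

\begin{lemma}\label{lin}
Let $\chi\in C_0^\infty(\R)$ and $\chi_T(t)=\chi(t/T)$. The following holds uniformly in $T$.

(i) Every $z\in X^r_T$ can be written as $z=\int e^{it\sigma}e^{-itH}f_\sigma\,d\sigma$ with $\int\|\widehat{f_\sigma}\|_{L^{r'}}d\sigma\lesssim\|z\|_{X^r_T}$. In particular $X\subset C^0(\R,\HH)$.

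(ii) $\|\chi_Te^{-itH}f\|_{X^r_T}\lesssim\|\widehat f\|_{L^{r'}}$.

(iii) If $r>1$ and $0\le t_0\le T$, then
$$\Big\|\chi_T\int_{t_0}^te^{-i(t-t')H}F(t')\,dt'\Big\|_{X^r_T}\lesssim L^2\|F\|_{Y^r_T}\,.$$
\end{lemma}

\begin{proof}
Part (i) follows from H\"older's inequality, because $\int\omega^{-1}\ell^{-r}d\sigma\lesssim1$. Part (ii) follows by rescaling $\sigma$.

Since $\ell\lesssim L^2\jb\sigma^{1/r'}$, it suffices to prove (iii) with $\|\ell\omega^{-1/r'}\widetilde F\|_{L^{r'}}$ on the right. For fixed $\xi$ this is a scale invariant statement about functions of $t$, so we may take $T=1$. The Fourier transform of $\chi(t)\int_{t_0}^te^{it'\sigma'}dt'$ at $\sigma$ is bounded by
$$C\jb{\sigma'}^{-1}\big(\jb{\sigma-\sigma'}^{-4}+\jb\sigma^{-4}\big)\,.$$
We apply Young's inequality to the first term, and H\"older's inequality as in (i) to the second.
\end{proof}

The next proposition is the case $n=2$ of \cite[Theorem 2.1]{GNT1}.

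\begin{prop}\label{disp}
We have $\|e^{-itH}f\|_{L^4(\R^{1+2})}\lesssim\|f\|_{L^2}$. If $\widehat f$ is supported in a dyadic annulus, then $\|e^{-itH}f\|_{L^\infty}\lesssim|t|^{-1}\|f\|_{L^1}$, uniformly in the annulus.
\end{prop}

Combining this with Lemma \ref{lin}(i), duality and $\int_{|\sigma|\le1}\omega^{-1}d\sigma\lesssim L$, we obtain the space-time bounds
\begin{equation}\label{Str}
\|z\|_{L^4}\lesssim\|z\|_{X^2_T}\,,\quad\|z\|_{L^\infty}\lesssim\|\Lambda^2z\|_{X^2_T}\,,\quad\|F\|_{Y^2_T}\lesssim\|F\|_{L^2}+L\|F\|_{L^{4/3}}\,.
\end{equation}
Directly from the definition we also have
\begin{equation}\label{triv}
\|z\|_{L^2}\lesssim T^{\frac12}\|z\|_{X^2_T}\,,\qquad\|F\|_{Y^2_T}\lesssim T^{\frac12}\|F\|_{L^2}\,.
\end{equation}

We need the following special case of the nonlinear Loomis--Whitney inequality \cite[Theorem 1.2]{BHT}.

\begin{prop}\label{LW}
There is $c_0>0$ with the following property. For $j=1,2,3$ let $\Sigma_j\subset\R^3$ be a translate of a surface $\{x_j=\varphi_j(x'),\ |x'|<\frac14\}$, where $x'$ denotes the other two coordinates and $\|\varphi_j\|_{C^2(\R^2)}\le c_0$. Then
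$$\|(f_1\,d\Sigma_1)*(f_2\,d\Sigma_2)\|_{L^2(\Sigma_3)}\lesssim\|f_1\|_{L^2(\Sigma_1)}\|f_2\|_{L^2(\Sigma_2)}$$
with an absolute constant.
\end{prop}

Finally, $H$ and $\nabla H$ are semialgebraic functions on $\R^2\setminus\{0\}$. We use three standard facts from \cite{BCR}.
\begin{itemize}
\item[(S1)] A set defined by a first order formula from semialgebraic sets is semialgebraic.
\item[(S2)] In a semialgebraic family of sets, the number of connected components is uniformly bounded.
\item[(S3)] A positive nonincreasing semialgebraic function of $N\in[2,\infty)$ is larger than $N^{-A}$ for some $A>0$.
\end{itemize}

\section{Reformulation of the problem and resonance structure}

The operator $(2-\Delta)^{-1}$ is convolution with a kernel of $L^1$ norm $\frac12$. Iterating \eqref{inv} therefore expresses $u_1-\operatorname{Re}z$ as a sum over $m\ge2$ of superpositions of products of $m$ translates of $\operatorname{Re}z$ and $u_2$. The superposition of degree $m$ has total mass at most $C^m$, by comparison with the analytic solution $y(x)$ of $y=x+\frac12(y^2+x^2)$, $y(0)=0$.

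We insert this expansion into \eqref{defN}. Let $v_j$ stand for $z_j$ or $\overline{z_j}$, and let $\theta_j$ stand for $v_j$ or $U^{-1}v_j$. Put $R=\partial_i(2-\Delta)^{-1}$ and $S=\partial_iU^{-1}$ with $i\in\{1,2\}$. A \emph{model term} $\MM(z_1,\dots,z_m)$ is one of
\begin{align*}
&U(v_1v_2)\,,\quad R(v_1Sv_2)&&(m=2),\\
&U(\theta_1\theta_2v_3)\,,\quad U^2(\theta_1\theta_2\theta_3)\,,\quad R(\theta_1\theta_2Sv_3)&&(m=3),\\
&U(\theta_1\cdots\theta_m)\,,\quad U^2(\theta_1\cdots\theta_m)\,,\quad R(\theta_1\cdots\theta_{m-1}Sv_m)&&(m\ge4).
\end{align*}
Then
\begin{equation}\label{series}
\NN(z)=\sum_{m\ge2}\int\MM\big(z(\cdot-y_1),\dots,z(\cdot-y_m)\big)\,d\mu_m(\MM,y_1,\dots,y_m)\,,
\end{equation}
where $\mu_m$ is a complex measure of total variation at most $C^m$. All our norms are translation invariant, so it suffices to estimate model terms. We shall prove two estimates, for $r>1$ close enough to $1$.

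\medskip
1. For arbitrary arguments,
\begin{equation}\label{A}
\|\Lambda^\delta\MM(z_1,\dots,z_m)\|_Y\le C^mL\prod_{j=1}^m\|\Lambda^{-\delta}z_j\|_X\,.
\end{equation}

2. Fix a real $\chi\in C_0^\infty((\frac12,3))$ with $\chi=1$ on $[1,2]$, and let
\begin{equation}\label{phi}
\phi=\chi_Te^{-itH}g\,,\qquad g\in L^1\,,\quad\operatorname{supp}\widehat g\subset\Omega_N\,.
\end{equation}
If one argument of $\MM$ is $\Pi_Nz$ and all the others are spatial translates of $\phi$, then
\begin{equation}\label{B}
\|\Pi_N\MM\|_Y\le\big(CN^CT^{-c}\|g\|_{L^1}\big)^{m-1}\|z\|_X\,.
\end{equation}
\medskip

The quadratic terms require information about the resonant set. For signs $\iota_j=\pm1$ and nonzero frequencies with $\xi_1+\xi_2+\xi_3=0$, put
$$\Phi=\sum_{j=1}^3\iota_jH(\xi_j)\,,\qquad V_j=\iota_j\nabla H(\xi_j)\,,\qquad D=(V_1-V_3)\wedge(V_2-V_3)\,.$$
We have
\begin{equation}\label{derH}
H'(k)=\frac{2+2k^2}{\sqrt{2+k^2}}\sim\jb k\,,\qquad H''(k)=\frac{2k(3+k^2)}{(2+k^2)^{3/2}}\sim\frac k{\jb k}\,.
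\end{equation}

\begin{lemma}\label{trans}
There is $A>0$ such that, with $\sigma_N=N^{-A}$,
$$|\Phi|+|D|\ge5\sigma_N\qquad\text{whenever }\xi_1,\xi_2,\xi_3\in\Omega_{2N}\,.$$
\end{lemma}

\begin{proof}
By compactness, (S1) and (S3), it suffices to show that $\Phi=0$ implies $D\neq0$. Put $k_j=|\xi_j|$. Then $V_j=c_j\xi_j$ with $c_j=\iota_jH'(k_j)/k_j$, and
$$D=(\xi_1\wedge\xi_2)\,c_1c_2c_3\,\big(c_1^{-1}+c_2^{-1}+c_3^{-1}\big)\,.$$
If $\Phi=0$, we may relabel so that $\iota_1=\iota_2=-\iota_3$ and $H(k_3)=H(k_1)+H(k_2)$. Since $H(k)/k$ is strictly increasing, $\max(k_1,k_2)<k_3<k_1+k_2$. Hence $\xi_1\wedge\xi_2\ne0$. Since $H'$ is increasing, we also have
$$\frac{k_3}{H'(k_3)}<\frac{k_1}{H'(k_1)}+\frac{k_2}{H'(k_2)}\,,$$
so the last factor of $D$ does not vanish either.
\end{proof}

The next lemma says that in velocity space no piece of a resonant curve is straight. It is the source of the gain in \eqref{B}.

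\begin{lemma}\label{curv}
Let $N\ge2$, $\rho\ge0$, $\eta\in\Omega_N$, $\tau\in\R$, and let $\mathcal L\subset\R^2$ be a line. Then the set
$$E=\big\{\zeta\in\Omega_N:\ H(\zeta+\eta)^2=(H(\zeta)+\tau)^2\,,\ \operatorname{dist}(\nabla H(\zeta),\mathcal L)\le\rho\big\}$$
has length at most $CN^2\rho^c$, with absolute constants $C,c>0$.
\end{lemma}

\begin{proof}
{\bf Step 1: $E$ is finite if $\rho=0$.} The map $\zeta\mapsto V=\nabla H(\zeta)$ is an analytic diffeomorphism of $\R^2\setminus\{0\}$ onto $\{|V|>\sqrt2\}$, and $H(\zeta+\eta)^2$ is a polynomial. Suppose that $E$ is infinite. By analyticity, the equation in the definition of $E$ then holds on a whole component of $\mathcal L\cap\{|V|>\sqrt2\}$. Every such component contains a half-line. Far out on this half-line we must have $H(\zeta+\eta)-H(\zeta)=\tau$.

Write $H(\zeta)=h(x)$ with $x=|\zeta|^2$ and $h(x)=\sqrt{x^2+2x}$. Then $h'\ge1$, and as $x\to\infty$
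$$h'(x)=1+\frac1{2x^2}+O(x^{-3})\,,\qquad h''(x)=O(x^{-3})\,.$$
From $h'\ge1$ we see that $|\zeta+\eta|^2-|\zeta|^2=2\zeta\cdot\eta+|\eta|^2$ stays bounded. Since $V=2h'(x)\zeta$, Taylor's formula gives
$$\tau=V\cdot\eta+|\eta|^2+\frac{|\eta|^2}{2x^2}+O(x^{-3})\,.$$
Thus $V\cdot\eta$ is bounded on the half-line, and hence constant. The last formula then forces $\eta=0$, a contradiction.

{\bf Step 2: the bound.} By Step 1, $E$ has no interior points for any $\rho$. So it is semialgebraic of dimension at most one. Let $\pi_1,\pi_2$ be the coordinate projections. By (S2), all but finitely many fibres of $\pi_i|_E$ have at most $C$ points, and $\pi_iE$ has at most $C$ components. The length of $E$ is therefore at most $C\Gamma$, where $\Gamma$ is the largest length of an interval contained in $\pi_1E$ or $\pi_2E$.

Let $\rho(N)$ be the supremum of those $\rho\in[0,1]$ for which $\Gamma\le N^{-1}$ for all $\eta,\tau,\mathcal L$. This function is nonincreasing, and it is semialgebraic by (S1). It is also positive. Otherwise there would be sets $E_j$ with $\rho_j\to0$ and $\Gamma>N^{-1}$. As they are nonempty, their parameters stay in a compact set. Passing to the limit along a subsequence gives a set $E$ with $\rho=0$ one of whose projections contains an interval. This contradicts Step 1.

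By (S3), $\rho(K)>K^{-A'}$ for all $K\ge2$ and some $A'$. Given $\rho>0$, put $K=\rho^{-1/A'}$. If $K\ge N$, then $\Omega_N\subset\Omega_K$, and so $\Gamma\le K^{-1}$. If $K<N$, then $\Gamma\le2N\le2N^2K^{-1}$.
\end{proof}

\section{Bilinear estimates}

We begin with $r=1$. The following lemma takes the place of the integrals in \cite{FK}. We write $\delta_0$ for the Dirac measure.

\begin{lemma}\label{res}
For $\xi\ne0$, $\tau\in\R$, $\mu>0$ and either sign,
$$I:=\int_{\mu\le|\eta|\le2\mu,\ |\eta|\le|\xi-\eta|}\delta_0\big(H(\xi-\eta)\pm H(\eta)-\tau\big)\,d\eta\lesssim\frac\mu{|\xi|}\,.$$
\end{lemma}

\begin{proof}
Put $k=|\xi|$, $k_1=|\eta|$ and $k_2=|\xi-\eta|$. Then $k_2\sim\lambda:=\mu+k$. We also put
$$x=k_1+k_2-k\,,\quad y=k+k_1-k_2\,,\quad d=k_2-k_1=k-y\,,\quad\gamma=\lambda\jb\lambda^{-2}\,.$$
These quantities are nonnegative, and $\gamma k,\gamma\mu\le1$. By Heron's formula, the triangle with sides $k,k_1,k_2$ has area $\sim(\lambda kxy)^{1/2}$. Hence
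$$d\eta\sim\mu\lambda(\lambda kxy)^{-1/2}\,dk_1dk_2\,.$$
We integrate in $k_2$ and use \eqref{derH} and $x+y\sim\mu$. This gives
$$I\lesssim\Big(\frac{\mu\gamma}k\Big)^{\frac12}\int\big(x^{-\frac12}+y^{-\frac12}\big)\,dk_1\,,$$
where $k_2$ is now the function of $k_1$ defined by $H(k_2)\pm H(k_1)=\tau$. It remains to bound the last integral by a multiple of $B=(\mu/(\gamma k))^{1/2}$.

Let $\vartheta=H'(k_1)/H'(k_2)\in(0,1]$. By \eqref{derH}, $1-\vartheta\sim\gamma d$. The derivatives with respect to $k_1$ are
$$x'=1\mp\vartheta\,,\qquad y'=-d'=1\pm\vartheta\,.$$
Thus $x,y,d$ are monotone, and each of the two regions below is an interval of length at most $\mu$.

{\bf The region $d\ge k/2$.} Here $x',y'\gtrsim\gamma k$, so the integral is $\lesssim(\mu/(\gamma k))^{1/2}=B$.

{\bf The region $d<k/2$.} Here $k/2<y\le2k_1$, and so $k\lesssim\mu$. We have $\int y^{-1/2}dk_1\lesssim\mu k^{-1/2}\le B$. For the lower sign $x'\ge1$, and so $\int x^{-1/2}dk_1\lesssim\mu^{1/2}\le B$.

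For the upper sign we have $-2\le d'\le-1$ and $x'\gtrsim-\gamma(d^2)'$. If $d_0$ is the value of $d$ at the left endpoint, it follows that $x\gtrsim\gamma(d_0^2-d^2)$. Hence
$$\int x^{-\frac12}\,dk_1\lesssim\gamma^{-\frac12}\int_0^{d_0}\frac{dt}{\sqrt{d_0^2-t^2}}\lesssim\gamma^{-\frac12}\lesssim B\,.\qedhere$$
\end{proof}

For $r=1$ this bilinear bound controls the model terms of every degree.

\begin{lemma}\label{r1}
Let $0\le a<\frac14$ and $b>2$. Then
$$\|\jb\nabla^{b+1}\MM(z_1,\dots,z_m)\|_{Y^1_T}\le C^m\prod_{j=1}^m\|U^a\jb\nabla^bz_j\|_{X^1_T}\,.$$
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the symbol of $\MM$, and let $\xi=\xi_1+\dots+\xi_m$. At the cost of a factor $m^2$ we may relabel the frequencies so that $|\xi_1|\ge|\xi_2|\ge|\xi_j|$ for $j\ge3$. Put $U_j=U(\xi_j)\le1$. We have
$$|R(\xi)|\le\frac{U(\xi)}{\jb\xi}\,,\quad|S(\xi_j)|\lesssim\jb{\xi_1}\lesssim m\jb\xi\jb{\xi_2}\,,\quad U(\xi)\le mU_1\,.$$
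Therefore $|\mathfrak m|$ is bounded by $CmU(\xi)\jb{\xi_2}$ times
$$1\quad(m=2)\,,\qquad(U_2U_3)^{-1}\quad(m=3)\,,\qquad(U_1\cdots U_m)^{-1}\quad(m\ge4)\,.$$
As $U_1\ge U_2\ge U_j$ for $j\ge3$, in all cases
$$|\mathfrak m|\lesssim m\,U(\xi)\jb{\xi_2}\,U_2^{-\frac12}\prod_{j\ge3}U_j^{-\frac74}\,.$$

By Lemma \ref{lin}(i) it suffices to prove, for all $\tau$ and all signs, that
$$\int\delta_0\Big(\tau-\sum_j\iota_jH(\xi_j)\Big)|\mathfrak m|\prod_jU_j^{-a}\jb{\xi_j}^{-b}\,d\xi_2\cdots d\xi_m\le C^m\jb\xi^{-b-1}\,.$$
We use $U_1^{-a}\jb{\xi_1}^{-b}\le m^bU_2^{-a}\jb\xi^{-b}$. Then we integrate in $\xi_2$ by Lemma \ref{res}, keeping $\xi'=\xi-\xi_3-\dots-\xi_m$ fixed. This produces the factor
$$\sum_{\mu\ \mathrm{dyadic}}\frac\mu{|\xi'|}\,U(\mu)^{-\frac12-2a}\jb\mu^{1-b}\lesssim\frac1{|\xi'|}\,.$$

The remaining integrals are $m-2$ convolutions of $|\cdot|^{-1}$ with $G=U^{-\frac74-a}\jb\cdot^{-b}$. The function $G$ is radial, decreasing and integrable. The mean of $|\cdot|^{-1}$ over any disc centred at $\xi$ is $\lesssim|\xi|^{-1}$, so $G*|\cdot|^{-1}\le C|\cdot|^{-1}$. Altogether we obtain the bound $C^mU(\xi)|\xi|^{-1}\jb\xi^{-b}\le C^m\jb\xi^{-b-1}$.
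\end{proof}

We turn to $r=2$, where we can afford to lose any fixed power of $N$.

\begin{lemma}\label{r2}
If $z_1,z_2$ have spatial frequencies in $\Omega_N$, then
$$\|\Pi_N(v_1v_2)\|_{Y^2_T}\lesssim LN^C\|z_1\|_{X^2_T}\|z_2\|_{X^2_T}\,.$$
\end{lemma}

\begin{proof}
The part of the output with modulation at least $\sigma_N$ is bounded by $N^C\|v_1v_2\|_{L^2}$, and \eqref{Str} applies. For the other part we use duality. We have to bound $\int v_1v_2v_3\,dxdt$, where $v_3=\overline{z_3}$, the function $z_3$ has frequencies in $\Omega_N$ and modulation at most $\sigma_N$, and $\|\omega^{1/2}\widetilde{z_3}\|_{L^2}\le1$. Such a $z_3$ has a representation as in Lemma \ref{lin}(i) with bound $CL^{1/2}$. In particular $\|z_3\|_{L^4}\lesssim L^{1/2}$.

If $z_1$ or $z_2$ has modulation at least $\sigma_N$, we put it in $L^2$ and the other two factors in $L^4$. In the remaining case we decompose all three factors by Lemma \ref{lin}(i). It then suffices to show that
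\begin{equation}\label{tri}
\int\delta_0(\Phi-\sigma)\prod_{j=1}^3|f_j(\xi_j)|\,d\xi_1d\xi_2\lesssim N^C\prod_{j=1}^3\|f_j\|_{L^2}
\end{equation}
for $|\sigma|\le3\sigma_N$ and $\operatorname{supp}f_j\subset\Omega_N$.

Cover $\Omega_N$ by squares of side $N^{-C_2}$. Their number is polynomial in $N$, so we may assume that each $f_j$ is supported in one square. We may also assume that the three squares contain points with sum zero and $\Phi=\sigma$. At these points the normals $n_j=(1,-V_j)$ to the graphs of $\iota_jH$ have determinant $\pm D$, and $|D|\ge\sigma_N$ by Lemma \ref{trans}.

Hence the linear map $x\mapsto(n_j\cdot x)_{j=1,2,3}$ and its inverse have norm $\lesssim N^C$. This map takes the three tangent planes to the coordinate planes. We compose it with a dilation by $N^{C_1}$, and choose first $C_1$ and then $C_2$ large. Since $|\nabla^2H|\lesssim N$ on $\Omega_{2N}$, the images of the three graphs lie in surfaces as in Proposition \ref{LW}. This remains true when the third graph is shifted by $\sigma$ and reflected in the origin. All Jacobians and surface elements are bounded above and below by powers of $N$. Thus Proposition \ref{LW} gives \eqref{tri}.
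\end{proof}

If one factor is a linear wave with integrable data, we gain a power of $T$.

\begin{lemma}\label{gain}
Let $z_1=\phi$ be as in \eqref{phi}, and let $z_2$ have spatial frequencies in $\Omega_N$. Then
$$\|\Pi_N(v_1v_2)\|_{Y^2_T}\lesssim N^CT^{-c}\|g\|_{L^1}\|z_2\|_{X^2_T}\,.$$
\end{lemma}

\begin{proof}
We have $g=g*\mathcal F^{-1}\beta_N$. By translation invariance we may therefore replace $\widehat g$ by $\beta_N$ and $\|g\|_{L^1}$ by $1$. Proposition \ref{disp} gives $\|\phi\|_{L^\infty}\lesssim N^CT^{-1}$.

Suppose first that $z_2$ or the output has modulation at least $\sigma_N$. Then one of the two factors $T^{1/2}$ in \eqref{triv} can be replaced by $N^C$, and we obtain the bound $N^CT^{-1/2}$.

In the remaining case we use duality and Lemma \ref{lin}(i) as in the previous proof. The resulting factor $L^{1/2}$ is absorbed by decreasing $c$. Write
$$\xi_3=\xi\,,\quad\xi_2=\eta\,,\quad\xi_1=-\xi-\eta\,,\quad\Psi(\xi,\eta)=\Phi-\sigma\,,\quad K(y)=T\widehat\chi(Ty)\,,$$
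where $|\sigma|\le2\sigma_N$. We must show that the operator with kernel $K(\Psi)\prod_j\beta_N(\xi_j)$ has norm $\lesssim N^CT^{-c}$ on $L^2$.

Let $\varphi$ be an even cutoff which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Up to an error of norm $\lesssim N^CT^{-1}$, the operator is
$$\mathcal Af(\xi)=\int K(\Psi(\xi,\eta))\,\alpha(\xi,\eta)f(\eta)\,d\eta\,,\qquad\alpha=\varphi(\Psi/\sigma_N)\prod_j\beta_N(\xi_j)\,.$$
On the support of $\alpha$, the derivatives of $\alpha$ and $\Psi$ up to order three are $\lesssim N^C$. By Lemma \ref{trans} we have $|D|\ge\sigma_N$ there, and so
\begin{equation}\label{grad}
|\nabla_\eta\Psi|=|V_2-V_1|\gtrsim N^{-C}\,,\qquad|\nabla_\xi\Psi|=|V_3-V_1|\gtrsim N^{-C}\,.
\end{equation}
Since $\|K\|_{L^1}\lesssim1$, Lemma \ref{res} gives
\begin{equation}\label{schur}
\sup_\xi\int_{\{\eta:\,(\xi,\eta)\in\operatorname{supp}\alpha\}}|K(\Psi)|\,d\eta\lesssim N^C\,.
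\end{equation}

In the rest of the proof a prime means that $\xi$ is replaced by $\xi'$. The kernel of $\mathcal A\mathcal A^*$ is
$$\int K(\Psi)\overline{K(\Psi')}\,\alpha\alpha'\,d\eta\,.$$
Put
$$J=\nabla_\eta\Psi\wedge\nabla_\eta\Psi'=(V_2-V_1)\wedge(V_2-V_1')\,,\qquad\rho=T^{-1/5}\,.$$
We split the kernel by inserting $\varphi(J/\rho)$ and $1-\varphi(J/\rho)$. Both parts are Hermitian.

{\bf The part $|J|\le2\rho$.} Fix $(\xi,\eta)\in\operatorname{supp}\alpha$. By \eqref{grad}, the point $V_1'=\iota_1\nabla H(-\xi'-\eta)$ lies within $CN^C\rho$ of the line through $V_1$ and $V_2$. In the variable $\zeta=-\xi'-\eta$, the relevant part of each level set of $\Psi'$ is thus contained in a set $E$ as in Lemma \ref{curv}, with $2N$ in place of $N$. The coarea formula and \eqref{grad} give
$$\int_{|J|\le2\rho}|K(\Psi')\alpha'|\,d\xi'\lesssim N^C\rho^c\,.$$
By \eqref{schur} and Schur's test, this part has norm $\lesssim N^C\rho^c$.

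{\bf The part $|J|\ge\rho$.} The vector field $Zf=J^{-1}\nabla_\eta f\wedge\nabla_\eta\Psi'$ satisfies $Z\Psi=1$ and $Z\Psi'=0$. Since $\chi$ vanishes near $0$, $\widehat\chi$ is the second derivative of a Schwartz function $K_2$. Thus
$$K(\Psi)=T^{-1}Z^2\big[K_2(T\Psi)\big]\,.$$
We integrate by parts twice. No derivative falls on $K(\Psi')$, and each step costs at most $CN^C\rho^{-2}$. By \eqref{schur}, this part of the kernel is $\lesssim N^C\rho^{-4}T^{-1}$. It is supported in $\Omega_{2N}\times\Omega_{2N}$, so its norm is $\lesssim N^CT^{-1/5}$.

Together the two parts give $\|\mathcal A\|^2\lesssim N^CT^{-c}$.
\end{proof}

\section{Proof of (\ref{A}), (\ref{B}) and Theorem \ref{Thm}}

On the Fourier side all our norms are weighted Lebesgue norms, and a model term is complex multilinear in $v_1,\dots,v_m$. We may therefore use complex interpolation with change of weights. With the parameter $\theta=2/r'$, the spaces $X^1_T$ and $X^2_T$ give $X^r_T$, and the spaces $Y^1_T$ and $Y^2_T$ give $Y^r_T$.

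\begin{proof}[Proof of \eqref{A}]
Apply Lemma \ref{r1} with $a=\frac18+2\delta<\frac14$ and $b=s-2\delta>2$. Since $W\Lambda^{2\delta}\le\jb\xi^{b+1}$ as symbols, we get
\begin{equation}\label{A1}
\|W\Lambda^{2\delta}\MM\|_{Y^1_T}\le C^m\prod_j\|W\Lambda^{-2\delta}z_j\|_{X^1_T}\,.
\end{equation}
We claim that for some $C_*$ depending only on $s$,
\begin{equation}\label{A2}
\|W\Lambda^{-C_*}\MM\|_{Y^2_T}\le C^mL\prod_j\|W\Lambda^{C_*}z_j\|_{X^2_T}\,.
\end{equation}
The symbols $W^{\pm1}$, $U^{\pm1}$, $R$ and $S$ are bounded by powers of $\Lambda$, so it suffices to consider a plain product $v_1\cdots v_m$.

For $m=2$ we decompose the two inputs and the output dyadically, according to the size of $\Lambda$. We apply Lemma \ref{r2} with $N$ comparable to the largest of the three sizes, and sum. For $m\ge3$ we use \eqref{Str}. We put two factors in $L^4$ for the $L^2$ norm, three factors in $L^4$ for the $L^{4/3}$ norm, and the others in $L^\infty$. This proves \eqref{A2}.

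Now choose $r_0>1$ so that $1<r<r_0$ implies $r'\ge20$ and $2\delta(1-\theta)-C_*\theta\ge\delta$. Then \eqref{A} follows by interpolation between \eqref{A1} and \eqref{A2}.
\end{proof}

\begin{proof}[Proof of \eqref{B}]
The multipliers $U^{-1}$ and $S$ increase $\|g\|_{L^1}$ by at most a factor $CN^C$. The other multipliers and weights also cost at most $CN^C$ each. Put $G=CN^C\|g\|_{L^1}$.

By \eqref{A1}, Lemma \ref{lin}(ii) and $\|\widehat g\|_{L^\infty}\le\|g\|_{L^1}$, the map $z\mapsto\Pi_N\MM$ has norm at most $G^{m-1}$ from $X^1_T$ to $Y^1_T$.

From $X^2_T$ to $Y^2_T$ its norm is at most $(GT^{-c})^{m-1}$. For $m=2$ this is Lemma \ref{gain}. For $m\ge3$, Proposition \ref{disp} and \eqref{triv} give the bound $T(G/T)^{m-1}\le(GT^{-1/2})^{m-1}$. Interpolation proves \eqref{B}, with $c$ depending on $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm}]
The equation is invariant under $z(t)\mapsto\overline{z(-t)}$, so we consider $t\ge0$. Let $f(t)=e^{itH}z(t)$.

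On $[0,2]$ we use Lemma \ref{lin} with $T=2$, $t_0=0$ and a cutoff equal to $1$ on $[0,2]$. Together with \eqref{series} and \eqref{A}, the contraction principle gives a solution with $\|f(t)-z_0\|_\HH\le\epsilon$.

Now let $T=2^L$ with an integer $L\ge1$. Assume that the solution exists on $[0,T]$ and that
\begin{equation}\label{ind}
\|f(t)-f(2^j)\|_\HH\le\epsilon j^{-\nu-1}\qquad\text{for }2^j\le t\le2^{j+1}
\end{equation}
holds for $1\le j<L$. Then $\|f(t)\|_\HH\le4\epsilon$ on $[0,T]$. We extend the solution to $[T,2T]$ and prove \eqref{ind} for $j=L$. No constant below depends on $L$.

{\bf Step 1: splitting the profile.} Let $N=2^{\lceil\kappa L\rceil}\le T$, where $\kappa\in(0,1)$ will be fixed in Step 2. By \eqref{ubound}, the products $u_1\nabla u_2$, $u_1^2$ and $|u|^2u$ in \eqref{defN} are $O(\epsilon^2)$ in $L^1_x$. For $0\le t\le N$, the symbol $\beta_Ne^{itH}$, multiplied by $1$, $U$, $U^2$ or $R$, has $H^2_\xi$ norm $\lesssim N^C$. It therefore defines an operator of norm $\lesssim N^C$ on $L^1$. Duhamel's formula gives
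$$\|P(f(N)-z_0)\|_{L^1}\lesssim\epsilon^2N^C\,,$$
where $P$ is the multiplier with symbol $\beta_N$.

Let $z_*$ be the restriction of $z_0$ to the set where $|z_0|\le\epsilon N^{-B}$, with $B(1-\frac qr)=s+1$. Since $\|z_0\|_{L^q}\le\epsilon$,
$$\|z_*\|_{L^r}\le\epsilon N^{-s-1}\,,\qquad\|z_0-z_*\|_{L^1}\le\epsilon N^{B(q-1)}\,.$$
The Hausdorff--Young inequality gives $\|Pz_*\|_\HH\lesssim\epsilon N^{-1}$. Put
$$g=P(f(N)-z_*)\,,\qquad h=f(T)-g=\big(f(T)-f(N)\big)+(1-P)f(N)+Pz_*\,.$$
Then $\operatorname{supp}\widehat g\subset\Omega_{2N}$, and
\begin{equation}\label{g}
\|g\|_{L^1}\lesssim\epsilon N^C\,,\qquad\|g\|_\HH+\|h\|_\HH\lesssim\epsilon\,,
\end{equation}
where $C$ does not depend on $\kappa$. Summing \eqref{ind} over $\lceil\kappa L\rceil\le j<L$, we also obtain
\begin{equation}\label{h}
\|\Lambda^{-\delta}h\|_\HH\lesssim\epsilon\big((\kappa L)^{-\nu}+N^{-\delta}\big)\le C_\kappa\,\epsilon L^{-\nu}\,.
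\end{equation}

{\bf Step 2: estimating the nonlinearity.} Let $\phi=\chi_Te^{-itH}g$, so that $\|\phi\|_X\lesssim\epsilon$. We shall use \eqref{B} with $2N$ in place of $N$. By \eqref{g} and $N\sim T^\kappa$, we can fix $\kappa$ so small that the bracket in \eqref{B} is $\lesssim\epsilon T^{-c/2}$. By Proposition \ref{disp} we can also arrange that
\begin{equation}\label{phidecay}
\|\phi\|_{L^\infty}+\|U^{-1}\phi\|_{L^\infty}\lesssim\epsilon T^{-\frac12}\,.
\end{equation}

For $\|w\|_X\lesssim\epsilon$ we expand \eqref{series} as
$$\NN(\phi+w)=\NN(\phi)+\NN_1w+\NN_2(w)\,.$$
Here $\NN_1w$ collects the terms with exactly one factor $w$, and $\NN_2(w)$ those with at least two.

Consider a term of degree $m$ in $\NN_1w$. If $w$ and the output both have frequencies in $\Omega_{2N}$, then \eqref{B} gives the bound $(C\epsilon T^{-c/2})^{m-1}\|w\|_X$. Otherwise the factors $\Lambda^{\pm\delta}$ in \eqref{A} give the bound $LN^{-\delta}(C\epsilon)^{m-1}\|w\|_X$. The same applies to $\NN(\phi)$, with one factor $\phi$ in the role of $w$. For small $\epsilon$ the sums over $m$ converge. Hence, for some $c_1>0$,
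\begin{equation}\label{N01}
\|\NN(\phi)\|_Y\lesssim\epsilon^2T^{-c_1}\,,\qquad\|\NN_1w\|_Y\lesssim\epsilon T^{-c_1}\|w\|_X\,.
\end{equation}
Moreover $\NN_2(0)=0$, and for $\|w\|_X,\|w'\|_X\lesssim\epsilon$ estimate \eqref{A} gives
\begin{equation}\label{N2}
\|\NN_2(w)-\NN_2(w')\|_Y\lesssim L\big(\|\Lambda^{-\delta}w\|_X+\|\Lambda^{-\delta}w'\|_X\big)\|\Lambda^{-\delta}(w-w')\|_X\,.
\end{equation}

{\bf Step 3: the contraction.} On the ball $\|y\|_X\le\epsilon L^{-\nu-1}$ define
$$\mathcal Ty=\chi_T\int_T^te^{-i(t-t')H}\NN(\phi+w)(t')\,dt'\,,\qquad w=\chi_Te^{-itH}h+y\,.$$
By \eqref{g} and \eqref{h}, we have $\|w\|_X\lesssim\epsilon$ and $\|\Lambda^{-\delta}w\|_X\lesssim\epsilon L^{-\nu}$. Lemma \ref{lin}(iii), \eqref{N01}, \eqref{N2} and $\nu\ge4$ imply
\begin{align*}
\|\mathcal Ty\|_X&\lesssim L^2\big(\epsilon^2T^{-c_1}+\epsilon^2L^{1-2\nu}\big)\lesssim\epsilon^2L^{-\nu-1}\,,\\
\|\mathcal Ty-\mathcal Ty'\|_X&\lesssim L^2\big(\epsilon T^{-c_1}+\epsilon L^{1-\nu}\big)\|y-y'\|_X\lesssim\epsilon\|y-y'\|_X\,.
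\end{align*}
If $\epsilon$ is small, independently of $L$, then $\mathcal T$ has a fixed point $y$. The function $z=\phi+w$ continues the solution to $[T,2T]$. On this interval
$$\|f(t)-f(T)\|_\HH=\|y(t)\|_\HH\le C\epsilon^2L^{-\nu-1}\le\epsilon L^{-\nu-1}\,.$$
This is \eqref{ind} for $j=L$, and the induction is complete.

The solution is therefore global. By \eqref{ind}, $f(t)$ converges in $\HH$ to some $f_+$, and $\|f(t)-f_+\|_\HH\lesssim\epsilon(\log(2+t))^{-\nu}$. The $L^\infty$ bounds on $[T,2T]$ follow from $z=\phi+w$, by \eqref{phidecay}, \eqref{emb} and $\|\Lambda^{-\delta}w\|_X\lesssim\epsilon L^{-\nu}$.
\end{proof}

\end{document}
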